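\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\title{Singularities without Shocks or Implosion for Compressible Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The breakdown of classical solutions is studied for the three-dimensional compressible Euler equations, with or without relaxation. Existence and uniqueness are first established in a class of flows with H\"older continuous vorticity, where relaxation makes small solutions global. In the same class, for every pressure law with positive sound speed and every relaxation time, we then construct a solution whose vorticity blows up at one point at a prescribed time. Up to and including that time, the density stays arbitrarily close to a constant in $H^3$ and the divergence of the velocity stays arbitrarily small in $H^2$. The singularity is therefore neither a shock nor an implosion. The data can be taken arbitrarily small in $H^s$ for any given $s$ below the critical index $5/2$.
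\end{abstract}

\noindent\textbf{Keywords:} compressible Euler equations, relaxation, classical solutions, vorticity blow-up, H\"older spaces

\medskip
\noindent\textbf{AMS subject classification:} 35Q31, 35B44, 35L45, 76N10

\section{Introduction and Main Results}

A barotropic gas which moves in $\R^3$ against a linear friction obeys the compressible Euler equations
\begin{equation}\label{euler}
\left\{
\begin{array}{l}
\partial_t\rho+\dive(\rho\bv)=0,\\[1mm]
\partial_t(\rho\bv)+\dive(\rho\bv\otimes\bv)+\nabla P(\rho)=-\dfrac{\rho\bv}{\tau}.
\end{array}\right.
\end{equation}
The unknowns are the density $\rho>0$ and the velocity $\bv$, and $\omega=\curl\bv$ is the vorticity. The pressure is any smooth function on $(0,\infty)$ with $P'>0$, for example $P=A\rho^\gamma$ with $A>0$ and $\gamma\ge1$. The relaxation time lies in $0<\tau\le\infty$, so the undamped equations are included. We fix a reference density $\bar\rho>0$ and prescribe
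\begin{equation}\label{data}
(\rho,\bv)(0,x)=(\rho_0,\bv_0)(x).
\end{equation}

The first question about \eqref{euler}, going back at least to Dafermos \cite{Da}, is when relaxation prevents a classical solution from breaking down. Small perturbations of $(\bar\rho,0)$ in Sobolev spaces of high enough order give global solutions \cite{STW,WY}. Coulombel and Goudon \cite{CG} made this uniform as $\tau\to0$ for isothermal flow. Xu and Wang \cite{XW} showed that smallness in the critical Besov space $B^{1+d/2}_{2,1}(\R^d)$ suffices, and justified the limit to the porous medium equation in that space. Later work treats general dissipative systems \cite{XK} and $L^p$ norms for the low frequencies \cite{CD,ZSL}. Large data are allowed when $\tau$ is small in terms of their Sobolev norm, see \cite{Pe} for isothermal flow and \cite{PSX} for the Euler--Poisson system. For $d=3$, all these results control at least $5/2$ derivatives in $L^2$ at high frequencies.

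The second question is how a solution breaks down when it does. The arguments of \cite{Si,STW} prove breakdown without describing it. Two mechanisms have been described in detail. One is the formation of a shock, where $\nabla\rho$ becomes unbounded \cite{CM,LS,BSV}. The other is implosion, where $\rho$ itself becomes unbounded \cite{MRRS}. Blow-up of the vorticity was obtained by Chen, Cialdea, Shkoller and Vicol \cite{CCSV} and by Chen \cite{Ch}, and there it is caused by an implosion. To our knowledge, every finite-energy singularity described so far away from vacuum and boundaries is driven by compression.

For the incompressible Euler equations, vortex stretching alone can create a singularity. This was proved for $C^{1,\alpha}$ velocities by Elgindi \cite{El}, with finite energy in \cite{EGM}, and by a different construction by C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. Two obstacles separate these results from \eqref{euler}. Sound waves do not preserve $C^{1,\alpha}$, and the theory of rough compressible flows \cite{DLMS,Wa,AZ} requires more than $3/2$ derivatives of the vorticity in $L^2$. Moreover, the low Mach number limit gives information only strictly before the singular time, whereas the sound emitted by the vortex must be controlled up to that time.

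In this paper we overcome both obstacles. For $0<\alpha<1/2$, let $X^\alpha$ be the space of pairs $(a,\bv)$ with finite norm
\[
\|(a,\bv)\|_{X^\alpha}=\|a\|_{H^3}+\|\dive\bv\|_{H^2}+\|\bv\|_{H^2}+\|\curl\bv\|_{C^\alpha}.
\]
It is embedded in $C^{1,\alpha}$. The first result says that \eqref{euler} has a classical theory in this space.

\begin{thm}\label{thm1}
Let $0<\alpha<1/2$, $0<\tau\le\infty$, $(\rho_0-\bar\rho,\bv_0)\in X^\alpha$ and $\rho_0>0$. For some $T_0>0$, the problem \eqref{euler}--\eqref{data} has a unique solution $(\rho,\bv)\in C^1([0,T_0]\times\R^3)$ such that $\inf\rho>0$ and $(\rho-\bar\rho,\bv)(t)$ is bounded in $X^\alpha$.

If $\tau<\infty$, there are $\delta_0,C_0>0$, depending on $\alpha,\tau,P,\bar\rho$, such that for $\|(\rho_0-\bar\rho,\bv_0)\|_{X^\alpha}\le\delta_0$ the solution is global and
\[
\sup_{t\ge0}\|(\rho-\bar\rho,\bv)(t)\|_{X^\alpha}\le C_0\|(\rho_0-\bar\rho,\bv_0)\|_{X^\alpha}.
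\]
\end{thm}

The main result is that these solutions can break down by a third mechanism, however strong the relaxation is.

\begin{thm}\label{thm2}
Let $0<\tau\le\infty$, $T>0$, $\delta>0$ and $2\le s<5/2$. There exist $\alpha\in(0,1/2)$ and a solution $(\rho,\bv)\in C^1([0,T)\times\R^3)$ of \eqref{euler}, with $\rho\ge\bar\rho/2$ and with $(\rho-\bar\rho,\bv)$ bounded in $X^\alpha$ on compact subintervals of $[0,T)$, which has the following properties.

{\rm(i)} The triple $(\rho-\bar\rho,\dive\bv,\bv)$ belongs to $C([0,T];H^3\times H^2\times H^s)$, and
\[
\sup_{0\le t\le T}\big(\|\rho-\bar\rho\|_{H^3}+\|\dive\bv\|_{H^2}+\|\bv\|_{H^s}\big)\le\delta .
\]
Moreover $\rho(T,\cdot)\equiv\bar\rho$ and $\dive\bv(T,\cdot)\equiv0$.

{\rm(ii)} For some constants $\lambda,C>0$ and all $0\le t<T$,
\[
\frac{\lambda}{T-t}\le\|\omega(t)\|_{L^\infty}\le\frac{\delta}{T-t},\qquad
\|\nabla\bv(t)\|_{L^\infty}\le\frac{C}{T-t}.
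\]

{\rm(iii)} The vorticity is supported in $\{|x|\le\delta\}$, and $\nabla\bv$ is bounded on $[0,T)\times\{|x|\ge r_0\}$ for every $r_0>0$.
\end{thm}

\begin{rem}
By (i), $\rho-\bar\rho$, $\nabla\rho$, $\dive\bv$ and the Mach number stay uniformly small. So no continuation criterion for the solutions of Theorem \ref{thm1} can be based on these quantities alone. There is no such vorticity blow-up in the plane, where $e^{t/\tau}\omega/\rho$ is transported.
\end{rem}

\begin{rem}
The index $5/2$ of \cite{XW} is optimal in the following sense. For $C^1$ data, no smallness condition in $B^{s}_{2,1}(\R^3)$ with $s<5/2$ guarantees a global classical solution, even if $\nabla\rho_0$, $\dive\bv_0$ and $\curl\bv_0$ are also small in $L^\infty$. The exponent $\alpha$ in Theorem \ref{thm2} is small and depends on $\delta$. We do not claim this kind of blow-up for data in $C^\infty$ or in $B^{5/2}_{2,1}$.
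\end{rem}

\begin{rem}
The solution is axisymmetric without swirl and has the hyperbolic geometry of \cite{El}. The idea of using infinitely many vortex rings, each strained by the larger ones, and of integrating backwards from the singular time comes from \cite{CMZ}. Tracking separated pieces of vorticity in a hyperbolic flow is also the method of \cite{BL,EJ}, and it is related to the key lemma of \cite{KS}. No theorem of these papers is used. We give a direct argument for the rings which tolerates any small symmetric Lipschitz perturbation of the velocity (Proposition \ref{prop-rings}). The sound is controlled by an estimate which gives the acoustic part one derivative more than the full velocity (Proposition \ref{prop-ac}). It is obtained by commuting with material derivatives, a device familiar from free boundary problems, see e.g.\ \cite{LL}.
\end{rem}

Section 2 collects some inequalities and properties of the Biot--Savart law. In Section 3 we symmetrize the system, derive the acoustic estimate and prove local existence. Section 4 completes the proof of Theorem \ref{thm1}. Theorem \ref{thm2} is proved in Section 5, which does not depend on Section 4. The Appendix contains the estimate of commutators.

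\medskip
\textbf{Notations.} Function spaces and space integrals are taken over $\R^3$. We write $\|\cdot\|_p$ for the $L^p$ norm, and the $C^\alpha$ norm includes the supremum. The material derivative is $D_t=\partial_t+\bv\cdot\nabla$, and $Q=\nabla\Delta^{-1}\dive$ is the projection onto gradients. Cylindrical coordinates are $(r,\varphi,z)$ with $z=x_3$. Balls $B(0,d)$ are closed. The constant $C$ may change from line to line.

\section{Preliminary}

We use three classical inequalities, see \cite{Ma,BCD}. The first is the Gagliardo--Nirenberg product estimate: if $f\in H^k\cap L^\infty$ is vector valued and $|\beta_1|+\dots+|\beta_m|=k$, then
\begin{equation}\label{GN}
\big\||\partial^{\beta_1}f|\cdots|\partial^{\beta_m}f|\big\|_2\le C\|f\|_\infty^{m-1}\|\nabla^kf\|_2 .
\end{equation}
The other two hold for $0<\alpha<1$, with $\vartheta=\alpha/(\alpha+5/2)$:
\begin{gather}
\|\bv\|_{C^{1,\alpha}}\le C\big(\|\bv\|_2+\|\dive\bv\|_{C^\alpha}+\|\curl\bv\|_{C^\alpha}\big),\label{schauder}\\
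\|f\|_{W^{1,\infty}}\le C\|f\|_2^{\vartheta}\|f\|_{C^{1,\alpha}}^{1-\vartheta}.\label{interp}
\end{gather}
Since $H^2\subset C^{1/2}$, \eqref{schauder} gives $X^\alpha\subset C^{1,\alpha}$.

For a divergence-free field $\omega\in C_c^\infty$, the Biot--Savart law
\[
\bu[\omega](x)=\frac1{4\pi}\int\frac{\omega(y)\times(x-y)}{|x-y|^3}\,dy
\]
gives the only divergence-free field in $L^2$ with curl $\omega$. It belongs to $H^\infty=\bigcap_kH^k$.

\begin{lem}\label{lem-BS}
Let $\bu=\bu[\omega]$, $\|\omega\|_\infty\le m$ and $\supp\omega\subset B(0,d)$.

{\rm(i)} If $\operatorname{dist}(x,\supp\omega)\ge h>0$, then $|\nabla^i\bu(x)|\le Cmd^3h^{-2-i}$ for $i=0,1,2$.

{\rm(ii)} If $\supp\omega\subset\{r\le b\}$, then $\|\bu\|_\infty\le Cmb$.

{\rm(iii)} $\|\nabla\bu\|_\infty\le Cm\log\big(2+d\|\nabla\omega\|_\infty/m\big)$.
\end{lem}

\begin{proof}
For (i), differentiate under the integral. For (ii), the integral of $|x-y|^{-2}$ in $y_3$ is $\pi|x'-y'|^{-1}$, where $x'=(x_1,x_2)$. The integral of this over a disc of radius $b$ is at most $2\pi^2b$.

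In (iii) we may assume $|x|\le2d$, by (i). Up to a term bounded by $C|\omega(x)|$, $\nabla\bu(x)$ is a principal value integral whose kernel is homogeneous of degree $-3$ and has mean zero on spheres. Splitting it at $|x-y|=h\le d$ gives the bound $Ch\|\nabla\omega\|_\infty+Cm\log(3d/h)$. Take $h=\min\{d,m/\|\nabla\omega\|_\infty\}$.
\end{proof}

We call a scalar or a velocity field \emph{symmetric} if it is invariant under all orthogonal transformations which map the $z$-axis to itself. A symmetric velocity has the form $\bv=v^r(r,z)e_r+v^z(r,z)e_z$, and its vorticity is $\omega^\varphi(r,z)e_\varphi$ with $\omega^\varphi$ odd in $z$. The field $Q\bv$ is again symmetric. Since $v^r$ vanishes on the axis and $v^z$ vanishes on the plane $z=0$,
\begin{equation}\label{segments}
\frac{|v^r(x)|}{r}\le\sup_{0\le\mu\le1}|\nabla\bv(\mu x',z)|,\qquad
\frac{|v^z(x)|}{|z|}\le\sup_{0\le\mu\le1}|\nabla\bv(x',\mu z)|.
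\end{equation}

\begin{lem}\label{lem-strain}
Let $\omega=\omega^\varphi(r,z)e_\varphi\in C_c^\infty(\R^3\setminus\{0\})$, with $\omega^\varphi$ odd in $z$. Then $\bu=\bu[\omega]$ is symmetric, and
\[
\nabla\bu(0)=\operatorname{diag}(-a,-a,2a),\qquad a=\frac3{8\pi}\int\frac{rz\,\omega^\varphi}{|x|^5}\,dx .
\]
\end{lem}

\begin{proof}
Symmetry follows from the uniqueness of $\bu$. Together with $\dive\bu=0$, it gives the form of the matrix. On the axis,
\[
u^z(0,0,\zeta)=\frac1{4\pi}\int\frac{r\,\omega^\varphi}{(r^2+(\zeta-z)^2)^{3/2}}\,dx .
\]
Differentiation at $\zeta=0$ gives the value of $2a$.
\end{proof}

\section{Symmetrization and local existence}

Introduce
\[
\varrho=\int_{\bar\rho}^{\rho}\frac{\sqrt{P'(y)}}{y}\,dy .
\]
This variable ranges over an open interval $\mathcal O\ni0$, on which the sound speed $c=\sqrt{P'(\rho)}$ is a smooth positive function of $\varrho$. The $H^3$ norms of $\varrho$ and $\rho-\bar\rho$ are equivalent as long as $\varrho$ stays in a compact subset of $\mathcal O$. With $U=(\varrho,\bv)$ and $\kappa=1/\tau$, the system \eqref{euler} becomes
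\begin{equation}\label{sym}
D_tU+c(\varrho)\cL U+\kappa(0,\bv)=0,\qquad \cL U=(\dive\bv,\nabla\varrho).
\end{equation}
In this section $\kappa$ is any real number, since we shall later reverse time. The vorticity satisfies
\begin{equation}\label{vort}
D_t\omega+\kappa\omega=\omega\cdot\nabla\bv-\omega\dive\bv .
\end{equation}

We recall the classical theory of the symmetric hyperbolic system \eqref{sym} from \cite{Ka,Ma}. Data in $H^\infty$, with $\varrho_0$ valued in $\mathcal O$, generate a unique local solution which is smooth in time with values in $H^\infty$. We call it a \emph{smooth solution}. It can be continued as long as $\varrho$ stays in a compact interval $K\subset\mathcal O$ and
\[
B(t)=\|\nabla U(t)\|_\infty
\]
stays bounded. If $U$ and $\widetilde U$ are solutions with $\varrho,\widetilde\varrho$ valued in $K$, then
\begin{gather}
\frac d{dt}\|U\|_{H^k}\le C(1+B)\|U\|_{H^k},\label{Hk}\\
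\frac d{dt}\|U-\widetilde U\|_2\le C(1+B+\widetilde B)\|U-\widetilde U\|_2,\label{L2}
\end{gather}
where $C$ depends only on $k,K,\kappa$ and the function $c$. The estimate \eqref{L2} holds for all $C^1$ solutions which are bounded in $H^1\cap W^{1,\infty}$. Comparing \eqref{vort} along two trajectories gives
\begin{equation}\label{holder}
e^{\kappa t}\|\omega(t)\|_{C^\alpha}\le\|\omega(0)\|_{C^\alpha}
+C\int_0^te^{\kappa t'}\big(B\|\omega\|_{C^\alpha}+\|\omega\|_\infty\|\nabla\bv\|_{C^\alpha}\big)dt'.
\end{equation}

For an integer $N\ge2$, set
\[
\cE_N=\|U\|_{H^{N-1}}+\|\nabla^{N-1}\cL U\|_2,\qquad \cR_N=(1+B)^N\|U\|_{H^{N-1}} .
\]
Thus $\cE_N$ is equivalent to $\|(\varrho,Q\bv)\|_{H^N}+\|\bv\|_{H^{N-1}}$, and $\|U\|_{X^\alpha}$ is equivalent to $\cE_3+\|\omega\|_{C^\alpha}$. Write $U^{(N)}=(\varrho^{(N)},\bv^{(N)})=D_t^NU$. The next lemma is proved in the Appendix.

\begin{lem}\label{lem-comm}
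Let $N\ge2$, and let $U$ be a smooth solution with $\varrho$ valued in $K$. Then
\begin{equation}\label{eqN}
D_tU^{(N)}+c\,\cL U^{(N)}+\kappa(0,\bv^{(N)})=F_N,
\end{equation}
and, with $C$ depending only on $N,K,\kappa$ and $c$,
\begin{gather}
\|F_N\|_2\le C\big(B\|\nabla^{N-1}\cL U\|_2+\cR_N\big),\label{FN}\\
\|U^{(N)}-(-c)^N\cL^NU\|_2\le C\cR_N .\label{ellN}
\end{gather}
\end{lem}

\begin{prop}\label{prop-ac}
Under the same assumptions, for $0\le t\le1$,
\[
\cE_N(t)\le C\Big(1+\sup_{[0,t]}B\Big)^N\exp\Big(C\int_0^tB\,dt'\Big)\,\cE_N(0).
\]
\end{prop}

\begin{proof}
The velocity component of $\cL U$ is a gradient. So Plancherel's theorem shows that $\|\cL^NU\|_2$ is equivalent to $\|\nabla^{N-1}\cL U\|_2$. By \eqref{ellN}, the quantities $\|U^{(N)}\|_2+\cR_N$ and $\cE_N+\cR_N$ are equivalent. Multiplying \eqref{eqN} by $U^{(N)}$ gives
\begin{multline}\label{enN}
\frac12\frac d{dt}\|U^{(N)}\|_2^2+\kappa\|\bv^{(N)}\|_2^2\\
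=\int\Big(\frac12|U^{(N)}|^2\dive\bv+\varrho^{(N)}\bv^{(N)}\cdot\nabla c+F_N\cdot U^{(N)}\Big).
\end{multline}
Hence, by \eqref{FN},
\[
\frac d{dt}\|U^{(N)}\|_2\le C(1+B)\big(\|U^{(N)}\|_2+\cR_N\big).
\]
We bound $\cR_N$ by \eqref{Hk} with $k=N-1$ and apply Gronwall's inequality.
\end{proof}

\begin{proof}[Proof of the local part of Theorem \ref{thm1}]
The range of $\varrho_0$ lies in the interior of a compact interval $K\subset\mathcal O$, at a positive distance from its endpoints. Mollify $U_0=(\varrho_0,\bv_0)$ with a nonnegative kernel. This preserves that distance and does not increase $\|U_0\|_{X^\alpha}$ or $\|\nabla U_0\|_\infty$. Consider the resulting smooth solution for $t\le1$, as long as
\begin{equation}\label{locboot}
\varrho\in K,\qquad B\le\|\nabla U_0\|_\infty+1 .
\end{equation}
Proposition \ref{prop-ac} bounds $\cE_3$. Then \eqref{schauder}, \eqref{holder} and Gronwall's inequality bound $\|U\|_{X^\alpha}$, and \eqref{sym} bounds $\|\partial_tU\|_2$. By \eqref{interp},
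\[
\|U(t)-U(0)\|_{W^{1,\infty}}\le Ct^\vartheta .
\]
These bounds do not depend on the mollification. So \eqref{locboot} persists on a common interval $[0,T_0]$.

By \eqref{L2}, the approximations converge in $C([0,T_0];L^2)$. By \eqref{interp} and \eqref{sym}, they converge uniformly together with their first derivatives. The limit is a $C^1$ solution bounded in $X^\alpha$. Uniqueness follows from \eqref{L2}.
\end{proof}

\section{Global existence}

In this section $\kappa>0$ is fixed.

\begin{prop}\label{prop-glob}
There are $\delta_1,C_1>0$ such that a smooth solution with $\|U\|_{X^\alpha}\le\delta_1$ on an interval $[0,T]$ satisfies $\|U(t)\|_{X^\alpha}\le C_1\|U(0)\|_{X^\alpha}$ there.
\end{prop}

\begin{proof}
Take $\delta_1$ so small that $\bar\rho/2\le\rho\le2\bar\rho$ and $\|U\|_{W^{1,\infty}}\le C\delta_1\le1$.

\medskip
\textbf{Step 1. The $H^2$ estimate.}
Let $\Pi''=P'(\rho)/\rho$ and $\Pi(\bar\rho)=\Pi'(\bar\rho)=0$. The energy $\int(\rho|\bv|^2/2+\Pi(\rho))$ is nonincreasing, so $\|U(t)\|_2\le C\|U(0)\|_2$. The usual energy estimate gives
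\[
\frac d{dt}\|U\|_{H^2}^2+2\kappa\|\bv\|_{H^2}^2\le C\delta_1\|U\|_{H^2}^2 .
\]
The nonlinear terms of \eqref{sym} are bounded in $H^1$ by $C\delta_1\|U\|_{H^2}$. Hence $I=\sum_{|\beta|\le1}\int\partial^\beta\bv\cdot\nabla\partial^\beta\varrho$ satisfies
\[
\frac{dI}{dt}+\frac{c(0)}2\|\nabla\varrho\|_{H^1}^2\le C\|\bv\|_{H^2}^2+C\delta_1\|U\|_{H^2}^2 .
\]
Choose $\nu>0$ small and then $\delta_1$ small. The functional $\mathcal H=\|U\|_{H^2}^2+\nu I$ is equivalent to $\|U\|_{H^2}^2$, and $\mathcal H'+C^{-1}\mathcal H\le C\|\varrho\|_2^2$. Therefore $\|U(t)\|_{H^2}\le C\|U(0)\|_{H^2}$.

\medskip
\textbf{Step 2. The acoustic part.}
Lemma \ref{lem-comm} gives
\[
\|U^{(2)}\|_2+\|F_2\|_2\le C\|U\|_{H^2},\qquad
\|F_3\|_2\le C\delta_1\|U^{(3)}\|_2+C\|U\|_{H^2}.
\]
To differentiate $\int\bv^{(2)}\cdot\bv^{(3)}$, use the velocity equation of \eqref{eqN} with $N=3$, integrate by parts, and use the density equation with $N=2$. The result is
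\[
\frac d{dt}\int\bv^{(2)}\cdot\bv^{(3)}\le\|\bv^{(3)}\|_2^2-\|\varrho^{(3)}\|_2^2
+C\|U\|_{H^2}\big(\|U^{(3)}\|_2+\|U\|_{H^2}\big).
\]
Set $\mathcal G=\|U^{(3)}\|_2^2+\kappa\int\bv^{(2)}\cdot\bv^{(3)}$. With \eqref{enN} and a small $\delta_1$, we obtain
\[
\mathcal G'+\frac{3\kappa}4\|U^{(3)}\|_2^2\le C\|U\|_{H^2}^2,\qquad
\big|\mathcal G-\|U^{(3)}\|_2^2\big|\le\frac12\|U^{(3)}\|_2^2+C\|U\|_{H^2}^2 .
\]
Thus $\mathcal G'+\frac\kappa2\mathcal G\le C\|U\|^2_{H^2}$. Step 1 and \eqref{ellN} now give $\cE_3(t)\le C\cE_3(0)$.

\medskip
\textbf{Step 3. The vorticity.}
By \eqref{holder}, $\|\omega(t)\|_{C^\alpha}\le e^{(C\delta_1-\kappa)t}\|\omega(0)\|_{C^\alpha}$. It remains to take $C\delta_1\le\kappa$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm1}]
We may assume $C_1\ge1$. If $\|U_0\|_{X^\alpha}\le\delta_1/(2C_1)$, a continuity argument shows that the solutions with mollified data are global and obey the bound of Proposition \ref{prop-glob}. We pass to the limit on every bounded time interval as in Section 3.
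\end{proof}

\section{Formation of the singularity}

We now prove Theorem \ref{thm2}. The dilation $U(t,x)\mapsto U(Tt,Tx)$ reduces the problem to the time interval $[0,1]$. The reversal $(\varrho,\bv)(t)\mapsto(\varrho,-\bv)(1-t)$ changes the sign of $\kappa$. We therefore consider \eqref{sym} with
\[
\kappa=-T/\tau ,
\]
and look for a solution which is singular at $t=0$ and classical for $0<t\le1$.

Fix the constants
\begin{equation}\label{const}
C_*=8^8e^{|\kappa|},\qquad \Lambda=2C_*^2,\qquad R=e^{3\Lambda},\qquad q=\frac1{64R}.
\end{equation}
Fix also a smooth field $\Omega=\Omega^\varphi(r,z)e_\varphi$, with $\Omega^\varphi$ odd in $z$, such that
\[
\supp\Omega\subset\{R\le r\le2R,\ 1\le|z|\le2\},\qquad z\Omega^\varphi\ge0,\qquad\int rz\,\Omega^\varphi dx=R^5 .
\]
Two parameters $\eps,\ell_0\in(0,1]$ will be chosen small, in this order. \emph{In this section $C$ depends only on $P,\bar\rho,\kappa,\Omega$ and $s$, and never on $\eps$, $\ell_0$ or the indices.} Put
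\[
A_k=\eps e^{\eps k},\qquad \ell_k=\ell_0q^k,\qquad V=\bu[\Omega].
\]
For $n\ge0$, let $U^n$ be the smooth solution with data
\begin{equation}\label{datan}
\varrho^n(0,x)=0,\qquad \bv^n(0,x)=\sum_{k=0}^nA_k\ell_kV(x/\ell_k).
\end{equation}
It is symmetric, by uniqueness. We omit the superscript while $n$ is fixed.

The initial vorticity is the sum of the fields $A_k\Omega(x/\ell_k)$, whose supports are disjoint. Let $S_k(t)$ be the image of the $k$-th support under the flow of $\bv$. We call it the $k$-th \emph{ring}; it has one half on each side of the plane $z=0$. Let $\omega_k$ be the part of $\omega$ carried by $S_k$, and let $\bu_k=\bu[\omega_k]$. Then
\[
\bv=Q\bv+\sum_{k=0}^n\bu_k .
\]
For symmetric flows $\omega\cdot\nabla\bv=(v^r/r)\omega$. So \eqref{vort} and the continuity equation give
\begin{equation}\label{Gamma}
D_t\Gamma_k=0,\qquad \Gamma_k=\frac{e^{\kappa t}\omega_k^\varphi}{\rho r}.
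\end{equation}
Let $a_k(t)$ be the number attached to $\omega_k(t)$ by Lemma \ref{lem-strain}. The axis and the plane $z=0$ are invariant under the flow, so $z\omega_k^\varphi\ge0$ and $a_k\ge0$. The total strain exerted on the $k$-th ring by the larger ones is measured by
\[
\eta_k(t)=\sum_{j<k}\int_0^ta_j\,dt' .
\]
It is nondecreasing in both $t$ and $k$, and $\eta_0=0$.

We make two \emph{a priori} assumptions. The first is that, for each $k\le n$, every trajectory $(r(t),z(t))$ in the $k$-th ring satisfies
\begin{equation}\label{H1}
\frac{r(t)}{r(0)}\,e^{\eta_k(t)}\in\Big[\frac12,2\Big],\qquad
\frac{z(t)}{z(0)}\,e^{-2\eta_k(t)}\in\Big[\frac12,2\Big].
\end{equation}
The second is that
\begin{equation}\label{H2}
\|(\varrho,Q\bv)(t)\|_{H^3}\le\eps .
\end{equation}
For small $\eps$, \eqref{H2} implies $\bar\rho/2\le\rho\le2\bar\rho$ and $\|\nabla(\varrho,Q\bv)\|_\infty\le C\eps$.

\begin{prop}\label{prop-rings}
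There is $\eps_0>0$, independent of $\ell_0$ and $n$, with the following property. Suppose that $\eps\le\eps_0$ and that \eqref{H1}--\eqref{H2} hold on $[0,t_*]\subset[0,1]$. Then on this interval \eqref{H1} holds with $[\frac23,\frac32]$ in place of $[\frac12,2]$, and for $0\le k\le n$,
\begin{gather}
C^{-1}A_k(2+te^{\eps k})^{-C}\le\|\omega_k\|_\infty\le CA_k(1+te^{\eps k})^{-2},\label{ra}\\
\|\nabla\bu_k\|_\infty\le CA_k(1+te^{\eps k})^{-3/2},\label{rb}\\
\|\nabla\omega_k\|_\infty\le Ce^{C\eps k}\ell_k^{-1},\qquad S_k(t)\subset B(0,8R\ell_02^{-k}).\label{rc}
\end{gather}
\end{prop}

\begin{proof}
Set
\[
m_k=A_ke^{-\eta_k},\qquad b_k=R\ell_ke^{-\eta_k},\qquad d_k=\ell_ke^{2\eta_k}.
\]
Note that $b_k\le Rd_k$. By \eqref{H1} and \eqref{Gamma},
\begin{gather}
S_k\subset\Big\{\frac{b_k}2\le r\le4b_k,\ \frac{d_k}2\le|z|\le4d_k\Big\}\subset B(0,8Rd_k),\label{pos}\\
C^{-1}m_k\le\|\omega_k\|_\infty\le Cm_k .\label{amp}
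\end{gather}

\textbf{Step 1. The strain produced by one ring.}
In the integral defining $a_k$, pass to the initial positions of the particles. The Jacobian is $\bar\rho/\rho$, and by \eqref{Gamma} the density cancels:
\[
a_k(t)=\frac{3e^{-\kappa t}}{8\pi}\int A_k\Omega^\varphi(x/\ell_k)\,
\frac{r(t)^2z(t)}{r(0)\,(r(t)^2+z(t)^2)^{5/2}}\,dx .
\]
By \eqref{H1}, the ratio of $r(t)^2z(t)$ to $r(0)^2z(0)$ lies in $[\frac18,8]$. If $\eta_k\le\Lambda$, then $d_k\le b_k$, so the distance to the origin on $S_k$ lies in $[b_k/2,8b_k]$. The normalization of $\Omega$ then gives
\begin{equation}\label{active}
C_*^{-1}A_ke^{5\eta_k}\le a_k\le C_*A_ke^{5\eta_k}\qquad\text{whenever }\eta_k\le\Lambda,
\end{equation}
with $C_*$ as in \eqref{const}. It is essential that $C_*$ does not depend on $\Lambda$. At all times $|z|\ge d_k/2$ on $S_k$, and hence
\begin{equation}\label{aupper}
a_k\le CA_ke^{-10\eta_k}\le Cm_k .
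\end{equation}

\textbf{Step 2. Decay of the vorticity.}
Since $\eps\le e^\eps-1\le2\eps$,
\begin{equation}\label{sumA}
\frac{e^{\eps k}-1}2\le\sum_{j<k}A_j\le e^{\eps k}=\frac{A_k}\eps .
\end{equation}
Suppose that $\eta_k(t)\le\Lambda$. By monotonicity, \eqref{active} applies on $[0,t]$ to every $j\le k$. So $\Lambda\ge t(e^{\eps k}-1)/(2C_*)$, and since $t\le1$,
\[
te^{\eps k}\le C_2:=1+2C_*\Lambda .
\]

Consequently, if $te^{\eps k}>C_2$, there is $t_k<t$ with $\eta_k(t_k)=\Lambda$. On $[0,t_k]$ we have $\eta_j\le\eta_k\le\Lambda$ for $j<k$, so \eqref{active} gives $a_j\le C_*^2(A_j/A_k)a_k$. Summing in $j$, integrating and using \eqref{sumA}, we find
\[
2C_*^2=\Lambda=\eta_k(t_k)\le\frac{C_*^2}{\eps}\int_0^{t_k}a_k\,dt' .
\]
This proves the key inequality
\begin{equation}\label{key}
\int_0^ta_k\,dt'\ge2\eps\qquad\text{whenever }te^{\eps k}>C_2 .
\end{equation}
Thus each such ring reduces the vorticity of all the smaller ones by a factor $e^{2\eps}$ at least, while $A_k$ grows only by a factor $e^\eps$ per ring.

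The number of integers $0\le j<k$ with $te^{\eps j}>C_2$ is at least $\eps^{-1}\log(te^{\eps k}/C_2)-1$. By \eqref{key}, $\eta_k(t)\ge2\log(te^{\eps k}/C_2)-2\eps$. Since also $\eta_k\ge0$,
\begin{equation}\label{mk}
m_k(t)\le CA_k(1+te^{\eps k})^{-2},\qquad
\int_0^tm_k\,dt'\le C\eps\min\{1,te^{\eps k}\}.
\end{equation}

Put $\sigma_k(t)=\log(2+te^{\eps k})$. We sum the second bound, treating the indices with $te^{\eps j}\le1$ as a geometric series and counting the others. With \eqref{aupper}, this gives
\begin{equation}\label{sigma}
\eta_k(t)+\sum_{j\le k}\int_0^tm_j\,dt'\le C\sigma_k(t).
\end{equation}
Now \eqref{ra} follows from \eqref{amp}, \eqref{mk} and \eqref{sigma}.

\medskip
\textbf{Step 3. The motion of the rings.}
By \eqref{aupper} and \eqref{mk}, $\eta_{k+1}-\eta_k\le C\eps$. For small $\eps$ we get $d_{k+1}\le2qd_k$, and hence
\begin{equation}\label{sep}
8Rd_k\le\frac{d_j}4,\qquad d_k\le2^{j-k}d_j\qquad(j<k).
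\end{equation}
Since $d_0=\ell_0$, this gives the inclusion in \eqref{rc}. We estimate each part of the velocity on $S_k$.

Let $j<k$. The ball $B(0,d_j/4)$ is at distance at least $d_j/4$ from $S_j$. By Lemma \ref{lem-BS}(i), on this ball
\begin{equation}\label{outer}
|\nabla\bu_j|+d_j|\nabla^2\bu_j|\le Cm_j .
\end{equation}
So $|\nabla\bu_j-\nabla\bu_j(0)|\le C2^{j-k}m_j$ on $B(0,8Rd_k)$. Applying \eqref{segments} to $\bu_j(x)-\nabla\bu_j(0)x$, we obtain
\[
\Big|\frac{u_j^r}r+a_j\Big|+\Big|\frac{u_j^z}z-2a_j\Big|\le C2^{j-k}m_j\qquad\text{on }S_k .
\]

Let $j>k$. The set $\{|z|\ge d_k/2\}$ is at distance at least $d_k/4$ from $S_j$. By Lemma \ref{lem-BS}(i), on this set
\begin{equation}\label{inner}
d_k^{-1}|\bu_j|+|\nabla\bu_j|\le Cm_j(d_j/d_k)^3\le C2^{k-j}m_j .
\end{equation}
This bounds $u_j^z/z$ directly, and it bounds $u_j^r/r$ through the first inequality in \eqref{segments}.

Let $j=k$. Lemma \ref{lem-BS}(ii) gives $|\bu_k|\le Cm_kb_k$. On $S_k$ we have $r\ge b_k/2$ and $|z|\ge b_k/(2R)$, so $|u_k^r/r|+|u_k^z/z|\le Cm_k$ there.

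Finally, by \eqref{segments} and \eqref{H2}, the field $Q\bv$ contributes at most $C\eps$ to $v^r/r$ and $v^z/z$. Altogether, along a trajectory in the $k$-th ring,
\[
\Big|\frac d{dt}(\log r+\eta_k)\Big|+\Big|\frac d{dt}(\log|z|-2\eta_k)\Big|
\le C\sum_{j=0}^n2^{-|j-k|}m_j+C\eps .
\]
By \eqref{mk}, the time integral of the right-hand side is at most $C\eps$. For small $\eps$ this is the claimed improvement of \eqref{H1}.

\medskip
\textbf{Step 4. The gradient estimates.}
Let $G_k(t)=\int_0^t\sup_{S_k(t')}|\nabla\bv|\,dt'$. Differentiating \eqref{Gamma} gives
\[
|\Gamma_k|\le CA_k\ell_k^{-1},\qquad|\nabla\Gamma_k|\le CA_k\ell_k^{-2}e^{G_k}.
\]
We have $\omega_k=e^{-\kappa t}\rho\,\Gamma_k\,(-x_2,x_1,0)$, with $r\le4R\ell_k$ on $S_k$ and $|\nabla\rho|\le C$. Therefore
\begin{equation}\label{gradw}
\|\nabla\omega_k\|_\infty\le CA_k\ell_k^{-1}e^{G_k}.
\end{equation}
Lemma \ref{lem-BS}(iii) with $d=8Rd_k$, together with \eqref{sigma}, yields
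\begin{equation}\label{logb}
\|\nabla\bu_k\|_\infty\le Cm_k\log\big(2+Ce^{3\eta_k+G_k}\big)\le Cm_k(\sigma_k+G_k).
\end{equation}
Adding \eqref{outer} and \eqref{inner}, we get
\[
G_k'\le C\eps+C\sum_{j<k}m_j+C\sum_{j>k}2^{k-j}m_j+Cm_k(\sigma_k+G_k).
\]
The function $\sigma_k$ is nondecreasing and at least $\log2$. So \eqref{mk}, \eqref{sigma} and Gronwall's inequality give $G_k\le C\sigma_k$. Then \eqref{rb} follows from \eqref{logb} and \eqref{mk}. The first bound in \eqref{rc} follows from \eqref{gradw}, because $\sigma_k\le\log3+\eps k$.
\end{proof}

Summing \eqref{rb} over $k\le n$ and using \eqref{H2}, we obtain on $[0,t_*]$
\begin{equation}\label{Bn}
\|\nabla U^n(t)\|_\infty\le C\min\{t^{-1},e^{\eps n}\},\qquad
\int_0^{t}\|\nabla U^n\|_\infty\,dt'\le C\eps(n+1).
\end{equation}
Energy estimates for $U^n$ therefore lose a factor $e^{C\eps n}$, which is only a small negative power of $\ell_n$. The extra derivative in Proposition \ref{prop-ac} compensates for this loss. Set $U^{-1}=0$ and $W^n=(\varrho^n,Q\bv^n)$.

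\begin{prop}\label{prop-sound}
If $\eps$ is small enough, and $\ell_0$ is small enough in terms of $\eps$, then every $U^n$ exists on $[0,1]$ and satisfies \eqref{H1}--\eqref{H2} there. Moreover,
\begin{equation}\label{sum}
\sum_{n\ge0}\ \sup_{[0,1]}\big(\|W^n-W^{n-1}\|_{H^3}+\|U^n-U^{n-1}\|_{H^s}\big)\le\frac\eps2 .
\end{equation}
\end{prop}

\begin{proof}
We first work on an interval $[0,t_*]\subset[0,1]$ where $U^n$ and $U^{n-1}$ both exist and satisfy \eqref{H1}--\eqref{H2}. The data \eqref{datan} satisfy $\cL U^n(0)=0$. By scaling,
\[
\cE_4(U^n(0))\le Ce^{\eps n}\ell_n^{-1/2},\qquad
\|U^n(0)-U^{n-1}(0)\|_2\le Ce^{\eps n}\ell_n^{5/2}.
\]
Proposition \ref{prop-ac} with $N=4$ and \eqref{Bn} give
\[
\|W^n\|_{H^4}+\|U^n\|_{H^3}\le Ce^{C\eps n}\ell_n^{-1/2}.
\]
The same bound holds for $U^{n-1}$. From \eqref{L2} and \eqref{Bn},
\[
\|W^n-W^{n-1}\|_2\le\|U^n-U^{n-1}\|_2\le Ce^{C\eps n}\ell_n^{5/2}.
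\]
Interpolation between these estimates gives
\[
\|W^n-W^{n-1}\|_{H^3}\le Ce^{C\eps n}\ell_n^{\frac14\cdot\frac52-\frac34\cdot\frac12}=Ce^{C\eps n}\ell_n^{1/4}
\]
and
\[
\|U^n-U^{n-1}\|_{H^s}\le Ce^{C\eps n}\ell_n^{5/2-s}.
\]
Let $\mu=\min\{\frac14,\frac52-s\}$, and take $\eps\le\eps_0$ with $e^{C\eps}\le2^\mu$. Since $q\le\frac14$,
\begin{equation}\label{incr}
\|W^n-W^{n-1}\|_{H^3}+\|U^n-U^{n-1}\|_{H^s}\le C_3\ell_0^\mu2^{-\mu n},
\end{equation}
where $C_3$ does not depend on $\eps,\ell_0,n$ or $t_*$. Take $\ell_0$ so small that
\[
C_3\ell_0^\mu\sum_{n\ge0}2^{-\mu n}\le\frac\eps2 .
\]

We now argue by induction. Suppose that $U^0,\dots,U^{n-1}$ exist and satisfy \eqref{H1}--\eqref{H2} on $[0,1]$. For $U^n$, both conditions hold strictly at $t=0$. As long as they hold, \eqref{Bn} and the bounds on $\rho$ allow the smooth solution to be continued. Proposition \ref{prop-rings} improves \eqref{H1}. Summing \eqref{incr} over the indices $0,\dots,n$ gives $\|W^n\|_{H^3}\le\eps/2$, which improves \eqref{H2}. By continuity, $U^n$ exists and satisfies both conditions on $[0,1]$. Finally, \eqref{sum} follows from \eqref{incr}.
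\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By \eqref{sum}, $U^n$ converges in $C([0,1];H^s)$ to some $U=(\varrho,\bv)$, and $W^n\to(\varrho,Q\bv)$ in $C([0,1];H^3)$. Both limits have norm at most $\eps/2$, and $\varrho(0)=0$, $Q\bv(0)=0$. This gives (i) once $\eps$ is small.

For $t>0$, interpolation between \eqref{ra} and \eqref{rc} gives
\[
\|\omega_k^n(t)\|_{C^\alpha}\le Ct^{-2}\ell_0^{-\alpha}\Big(e^{-(1-\alpha)\eps}\big(e^{C\eps}/q\big)^{\alpha}\Big)^k .
\]
Choose $\alpha\in(0,1/2)$ so small that the number in the large parentheses is less than $1$, and sum in $k$. Since $s\ge2$, the sequence $U^n$ is bounded in $X^\alpha$, uniformly on $[t_0,1]$ for each $t_0>0$. By \eqref{interp} and \eqref{sym}, it converges on $[t_0,1]\times\R^3$ uniformly together with its first derivatives. Hence $U$ is a $C^1$ solution on $(0,1]\times\R^3$, locally bounded in time with values in $X^\alpha$.

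The rings are disjoint, so \eqref{ra} gives
\[
\|\omega^n(t)\|_\infty\le C\eps\sup_{k}\frac{e^{\eps k}}{(1+te^{\eps k})^2}\le\frac{C\eps}t .
\]
Given $t\in(0,1]$, choose $k\ge0$ with $1\le te^{\eps k}<e^\eps$. For $n\ge k$, the lower bound in \eqref{ra} gives $\|\omega^n(t)\|_\infty\ge C^{-1}A_k\ge\eps/(Ct)$. Letting $n\to\infty$ and recalling \eqref{Bn}, we obtain
\[
\frac{\eps}{Ct}\le\|\omega(t)\|_\infty\le\frac{C\eps}t,\qquad\|\nabla\bv(t)\|_\infty\le\frac Ct .
\]
This gives (ii) once $\eps$ is small.

By \eqref{rc}, the vorticity is supported in $B(0,8R\ell_0)$. Given $r_0>0$, choose $k_0$ with $8R\ell_02^{-k_0}\le r_0/2$. For $k\ge k_0$ and $|x|\ge r_0$, Lemma \ref{lem-BS}(i) gives $|\nabla\bu_k^n(t,x)|\le CA_k8^{-k}r_0^{-3}$, which is summable in $k$. The terms with $k<k_0$ are bounded by \eqref{rb}, and $\nabla Q\bv^n$ is bounded by \eqref{H2}. This gives (iii) once $\ell_0$ is small.

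Undoing the time reversal and the dilation changes the norms by factors which depend only on $T$ and $s$. The proof of Theorem \ref{thm2} is complete.
\end{proof}

\section{Appendix}

Here we prove the commutator estimate of Section 3. The point is that the linear part of a material derivative of $U$ involves, at top order, only $\cL U$.

\begin{proof}[Proof of Lemma \ref{lem-comm}]
By a \emph{monomial} we mean an expression
\[
g(\varrho)\,\kappa^a\,\partial^{\beta_1}U_{i_1}\cdots\partial^{\beta_m}U_{i_m},\qquad a\ge0,\quad m\ge1,\quad|\beta_1|,\dots,|\beta_m|\ge1,
\]
where $g$ is smooth on $\mathcal O$, the $U_i$ are components of $U$, and the derivatives are spatial. Its \emph{weight} is $a+\sum|\beta_l|$ and its \emph{degree} is $a+m$. Let $\cM_j^p$ denote the finite sums of monomials of weight $j$ and degree at least $p$. Weights and degrees add under multiplication.

By \eqref{GN} with $f=\nabla U$, a monomial of weight $j$ and degree $p$ is bounded in $L^2$ by $CB^{m-1}\|\nabla^{j-p+1}U\|_2$. In particular,
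\begin{equation}\label{lower}
\|M\|_2\le C\cR_N\qquad\text{for }M\in\cM_N^2\text{ and for }M\in\cM_{N+1}^3 .
\end{equation}

The equation \eqref{sym} and the identity $[D_t,\partial_i]=-\partial_i\bv\cdot\nabla$ give
\begin{equation}\label{rule}
D_tg(\varrho)=-cg'(\varrho)\dive\bv,\qquad
D_t\partial^\beta U+c\,\partial^\beta\cL U\in\cM^2_{|\beta|+1}\quad(|\beta|\ge1).
\end{equation}
So $D_t$, like $\partial_i$, maps $\cM_j^p$ into $\cM_{j+1}^p$. Induction on $k\ge1$, starting from \eqref{sym} and using \eqref{rule}, yields
\begin{equation}\label{expand}
U^{(k)}-(-c)^k\cL^kU-(-\kappa)^k(0,\bv)\in\cM_k^2 .
\end{equation}
Together with \eqref{lower}, this proves \eqref{ellN}.

Applying $D_t^N$ to \eqref{sym} gives \eqref{eqN} with
\[
F_N=c\,\cL U^{(N)}-D_t^N(c\,\cL U).
\]
We have $D_tg(\varrho)=g'(\varrho)\varrho^{(1)}$ and $D_t\partial_iU^{(k)}=\partial_iU^{(k+1)}-\partial_i\bv\cdot\nabla U^{(k)}$. By induction, $F_N$ is a sum of terms of total weight $N+1$. Each is a function of $\varrho$ times a product of at least two factors, taken from
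\[
\varrho^{(k)}\quad(k\ge1,\text{ weight }k)\qquad\text{and}\qquad\nabla U^{(k)}\quad(k\ge0,\text{ weight }k+1).
\]
By \eqref{expand}, a factor of weight $j$ belongs to $\cM_j^1$. If $j\ge2$, it is, modulo $\cM_j^2$, a linear combination of the components of $\nabla^{j-1}\cL U$ with coefficients depending on $\varrho$.

Products of three or more factors belong to $\cM^3_{N+1}$. Modulo $\cM^3_{N+1}$, a product of two factors is bounded pointwise by
\[
C|\nabla U|\,|\nabla^{N-1}\cL U|\qquad\text{or by}\qquad
C|\nabla^{i}\cL U|\,|\nabla^{N-1-i}\cL U|,\quad1\le i\le N-2 .
\]
Both have $L^2$ norm at most $CB\|\nabla^{N-1}\cL U\|_2$; for the second we use \eqref{GN} with $f=\cL U$. In view of \eqref{lower}, this proves \eqref{FN}.
\end{proof}

\end{document}
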